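\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\smax}[1]{\operatorname{max}_{#1}}

\begin{document}
\title{Splitting Stein fillings along mixed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Christian and Menke showed that exact and weak fillings of a contact 3-manifold split along mixed tori. We prove that Stein fillings split into Stein fillings, from which they are recovered up to Stein deformation. The proof treats all three kinds of filling and applies to a larger class of convex surfaces, of any genus. It follows that negative contact surgery on a knot with stabilizations of both signs neither creates nor destroys Stein fillability. As an application, infinitely many hyperbolic integral homology spheres carry contact structures which are exactly fillable but not Stein fillable.
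\end{abstract}
\maketitle

\section{Introduction}

When a contact manifold is assembled from simpler pieces, one hopes that its fillings are assembled in the same way, out of fillings of the same kind. In this paper we prove such a statement for Stein fillings, and for a class of convex surfaces which contains the mixed tori of Christian and Menke \cite{CM18}. We then use it to separate exact from Stein fillability among hyperbolic homology spheres.

Let $(M,\xi)$ be a closed, cooriented contact 3-manifold, and let $(W,\omega)$ be a compact symplectic manifold with oriented boundary $M$. It is a \emph{weak filling} if $\omega|_\xi>0$, and an \emph{exact filling} if $\omega$ has a primitive restricting to a positive contact form for $\xi$. A \emph{Stein filling} is a Stein domain bounded by $M$ whose complex tangencies are $\xi$. The following results describe what is known about cutting fillings apart.

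\begin{itemize}
\item (Eliashberg \cite{Eli90}; see \cite[Theorem 16.7]{CE12}) A filling of a contact connected sum splits along a 3-ball. If the filling is Stein, so are the pieces.
\item (Christian--Menke \cite{CM18}) If $M$ contains a mixed torus, every exact or weak filling comes from another exact or weak filling by attaching a round 1-handle. The sequel \cite{CM19} treats \emph{splitting surfaces}, which are analogues in higher genus.
\item (Etnyre--Roy \cite{ER21}, Christian--Li \cite{CL23}, Christian--Shah \cite{CS25}) Repeated splitting along mixed tori classifies the exact fillings of lens spaces and of certain plumbed manifolds.
\item (Min \cite{Min22}) Strong fillings need not split along mixed tori into strong fillings. Min used the exact splitting to find hyperbolic homology spheres which are strongly but not exactly fillable.
\end{itemize}

In positive genus, these results show only that the pieces of a Stein filling are exact fillings. This is a real loss, since Bowden \cite{Bow12} found exactly fillable contact manifolds with no Stein filling.

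To state our result we introduce the surfaces along which we cut. The attaching arc of a bypass meets the dividing set three times, and the bypass \emph{straddles} the dividing curve through the middle point.

\begin{definition}\label{def:mixed}
A closed, connected convex surface $\Sigma\subset(M,\xi)$ with dividing set $\Gamma$ is \emph{mixed} if:
\begin{enumerate}
\item some component $P$ of $\Sigma\setminus\Gamma$ is planar, with boundary curves $e_0,e_1,\dots,e_g$;
\item on each side of $\Sigma$ there are $g$ bypasses, the $i$th of which straddles $e_i$ and has its endpoints on $\Gamma\setminus(e_1\cup\dots\cup e_g)$.
\end{enumerate}
The $2g$ bypasses must be disjoint, except that attaching arcs from opposite sides may meet.
\end{definition}

A mixed torus is a mixed surface with $g=1$. We recall this in Section~\ref{sec:tori}, along with the meaning of splitting with a given slope. The handles in the next statement are those of Avdek \cite{Avd21}, reviewed in Section~\ref{sec:handles}.

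\begin{theorem}\label{thm:main}
Let $\Sigma\subset(M,\xi)$ be a mixed surface, and let $W$ be a Stein (respectively, exact, weak) filling of $(M,\xi)$. Then $\Sigma$ has genus $g$ and $\Gamma=e_0\cup\dots\cup e_g$ divides it into two planar surfaces. Moreover, there is a possibly disconnected $W'$ such that:
\begin{itemize}
\item $W'$ is a Stein (respectively, exact, weak) filling of its boundary $(M',\xi')$;
\item $(M',\xi')$ is obtained by cutting $(M,\xi)$ along $\Sigma$ and gluing in two standard contact handlebodies;
\item as a Stein (respectively, exact, weak) filling, $W$ is deformation equivalent to $W'$ with a handle modeled on $\overline P$ attached, and the belt surface of the handle is isotopic to $\Sigma$ through convex surfaces.
\end{itemize}
If $\Sigma$ is a mixed torus with slopes $-1,\infty,s_2$, then the handle is a round 1-handle, and $(M',\xi')$ is the splitting of $(M,\xi)$ with some slope $0\le n\le s_2-1$.
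\end{theorem}

\begin{remark}
The exact and weak statements for tori are \cite[Theorem 1.1]{CM18}, which our proof does not use. The main new content is the Stein statement, for every $g\geq1$. The hypothesis is also weaker than that of \cite{CM19}, where both $R_+$ and $R_-$ must be connected and planar and the endpoints of the attaching arcs must be grouped along $e_0$. Here the grouping is not needed, and the shape of $R_\pm$ is a conclusion. Thus a mixed surface of any other shape obstructs weak fillability. We do not claim that $W'$ is unique.
\end{remark}

The proof draws on several earlier ideas. As in \cite{CM18}, we join holomorphic lifts of $R_+$ and $R_-$ by a family of curves. We first show that the bypasses give $e_1,\dots,e_g$ neighborhoods large enough to accept 2-handles of the kind introduced by Gay \cite{Gay02} (see also \cite{Wen13}), with the surface framing. The curves then become disks, and Eliashberg's filling method \cite{Eli90} applies. This method was used to cut a domain together with a complex curve in it by Orevkov \cite{Ore19}. To retain the Stein condition we work with plurisubharmonic functions for non-integrable structures, as in \cite{EG91,DS08}, and we sweep the filling by Levi-flat hypersurfaces, as Cieliebak and Eliashberg do for spheres \cite[Chapter 16]{CE12}. The estimate which makes these hypersurfaces strictly convex is of Diederich--Forn\ae ss type \cite{DF77}.

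Our first application concerns the surgeries studied in the exact and weak categories in \cite{CM18,Min22}. Write $S_\pm$ for the two Legendrian stabilizations.

\begin{theorem}\label{thm:surgery}
Let $L$ be an oriented Legendrian knot in a connected $(M,\xi)$, and let $(M_1,\xi_1)$ be obtained by contact $r$-surgery on $S_+S_-(L)$, with $r<0$ rational. Then $(M_1,\xi_1)$ is Stein fillable if and only if $(M,\xi)$ is. If $r=-1$, every Stein filling of $(M_1,\xi_1)$ is Stein deformation equivalent to a Stein filling of $(M,\xi)$ with a 2-handle attached along $S_+S_-(L)$.
\end{theorem}

The standard $S^3$ has one Stein filling up to deformation \cite[Chapter 16]{CE12}. So we obtain the following, which was known up to symplectomorphism and symplectic deformation \cite{CM18}.

\begin{corollary}
Legendrian surgery on a knot $S_+S_-(L)\subset(S^3,\xi_\std)$ yields a contact manifold with exactly one Stein filling up to Stein deformation equivalence.
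\end{corollary}

Bowden's examples are connected sums, and his obstruction relies on the reducing sphere. Theorem~\ref{thm:surgery} lets us transport the obstruction to other manifolds, much as Min does for exact fillings. We know of no earlier irreducible example.

\begin{theorem}\label{thm:hyperbolic}
Infinitely many hyperbolic integral homology 3-spheres carry contact structures which are exactly fillable but not Stein fillable.
\end{theorem}

\section{Background}

\subsection{Convex surfaces and bypasses}
Let $S$ be a closed oriented surface in $(M,\ker\alpha)$ and put $\beta=\alpha|_S$. By \cite{Gir91}, $S$ is convex if and only if $u\,d\beta+\beta\wedge du>0$ for some function $u$. It then has an \emph{invariant neighborhood} $S\times\RR$, with dividing set $\Gamma=\{u=0\}$ and regions $R_\pm=\{\pm u>0\}$. A \emph{convex isotopy} is an isotopy through convex surfaces. It changes the manifold cut along $S$ only by invariant collars. We use three standard facts.

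\begin{enumerate}
\item[(F1)] (Flexibility \cite{Gir91,Hon00}) Let $A\subset S$ be a possibly empty compact subsurface bounded by circles of singularities. Suppose that a singular foliation is divided by $\Gamma$ and agrees with the characteristic foliation near $\Gamma\cup A$. Then it becomes the characteristic foliation after $S$ is moved by an $\RR$-equivariant isotopy of $S\times\RR$ which is the identity near $(\Gamma\cup A)\times\RR$. In particular, disjoint closed curves in $S\setminus A$, each crossing $\Gamma$, can be made Legendrian in this way. The characteristic foliation determines the germ of $\xi$ along $S$.
\item[(F2)] (\cite{Ozb11}) Attaching a bypass amounts to attaching a contact 1-handle at the endpoints of the attaching arc, followed by a contact 2-handle. The attaching circle of the 2-handle follows the arc and returns over the 1-handle. It meets the dividing set twice, once on the straddled curve and once on the 1-handle.
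\item[(F3)] (\cite{Kan97,Hon00}) Two tight contact structures on a solid torus which induce the same convex boundary foliation, with two longitudinal dividing curves, are isotopic relative to the boundary.
\end{enumerate}

\begin{lemma}\label{lem:convex}
Let $t\colon S\to\RR$ and $t_*\in\RR$. Suppose that $\beta\wedge dt\ge0$, and that $(t-t_*)\,d\beta>0$ wherever $\beta\wedge dt=0$. Then $S$ is convex.
\end{lemma}

\begin{proof}
For $u=\sinh K(t-t_*)$, the form $u\,d\beta+\beta\wedge du$ is a positive multiple of $\tanh(K(t-t_*))\,d\beta+K\beta\wedge dt$. This is positive for all $K>0$ on a fixed neighborhood of the zeros of $\beta\wedge dt$, and positive elsewhere once $K$ is large.
\end{proof}

\subsection{$J$-convexity}
Let $J$ be an almost complex structure on a 4-manifold, not necessarily integrable. For a function $\rho$ write
\[
\lambda_\rho=-d\rho\circ J,\qquad L_\rho(v)=d\lambda_\rho(v,Jv),\qquad \partial\rho(v)=d\rho(v)-i\,d\rho(Jv).
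\]
We call $\rho$ \emph{$J$-convex} if $L_\rho(v)>0$ for all $v\ne0$. We call it \emph{level convex} if this holds for those $v\neq0$ with $\partial\rho(v)=0$. Regular level sets of level convex functions are \emph{$J$-convex hypersurfaces}, and $\lambda_\rho$ restricts to a contact form on them. Direct differentiation gives, for any $J$,
\begin{equation}\label{eq:chain}
L_{m(\rho_1,\rho_2)}(v)=\sum_i m_i\,L_{\rho_i}(v)+\sum_{i,j}m_{ij}\operatorname{Re}\bigl(\partial\rho_i(v)\overline{\partial\rho_j(v)}\bigr),
\end{equation}
where subscripts on $m$ denote partial derivatives. In particular, if $\rho$ is level convex on a compact set, then $e^{K\rho}$ is $J$-convex there for large $K$.

We write $\smax{\eta}$ for the usual regularized maximum of two real numbers. It is smooth, convex and nondecreasing, and commutes with adding a constant to both arguments. It lies between $\max$ and $\max+\eta$, and equals $\max$ when the arguments differ by at least $\eta$. By \eqref{eq:chain} it preserves $J$-convexity. Hence, if $\rho_1,\rho_2$ are level convex on a compact set, so is
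\begin{equation}\label{eq:max}
m(\rho_1,\rho_2)=K^{-1}\log\smax{\eta}(e^{K\rho_1},e^{K\rho_2})
\end{equation}
for large $K$. Its differential is a nonnegative combination of $d\rho_1$ and $d\rho_2$, with coefficients not both zero.

Now let $Y$ be a hypersurface with a submersion $t\colon Y\to\RR$ whose fibers are holomorphic curves. Given $t_*\in\RR$, consider the following condition on a function $\rho$ at a level $c$:
\begin{equation}\label{eq:star}
\parbox{0.8\textwidth}{at each point of $Y\cap\{\rho=c\}$ where $d\rho$ vanishes on the fiber, we have $d\rho|_Y=a\,dt$ with $a\,(t-t_*)>0$.}\tag{$\ast$}
\end{equation}

\begin{lemma}\label{lem:star}
If $\rho$ is level convex and satisfies \eqref{eq:star}, and $S=Y\cap\{\rho=c\}$ is compact, then $S$ is a smooth surface in $\{\rho=c\}$ satisfying the hypotheses of Lemma~\ref{lem:convex}.
\end{lemma}

\begin{proof}
The intersection is transverse by \eqref{eq:star}. Orient $Y$ by the fibers and $dt$, and orient $S$ as the boundary of $Y\cap\{\rho\le c\}$. Then a 2-form is positive on $S$ when its product with $d\rho$ is positive on $Y$. The form $d\rho\wedge\lambda_\rho$ is nonnegative on each fiber, and vanishes only where $d\rho$ vanishes on the fiber. So $\beta\wedge dt\ge0$, with equality only at such points. There $d\rho\wedge d\lambda_\rho=a\,dt\wedge d\lambda_\rho$ has the sign of $a$, by level convexity.
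\end{proof}

\subsection{Fillings and almost complex structures}
A \emph{deformation} of weak or exact fillings is a smooth family of such fillings. For Stein fillings we work with Weinstein homotopies. This loses nothing. By \cite[Theorem 1.1]{CE12}, every Weinstein domain is homotopic to a Stein domain, and Stein domains with homotopic Weinstein structures are Stein deformation equivalent.

A $J$-convex function $\psi$ defines a Weinstein structure even when $J$ is not integrable. Indeed, $d\lambda_\psi$ tames $J$, and the Liouville field $Z$ of $\lambda_\psi$ satisfies $d\psi(Z)=d\lambda_\psi(Z,JZ)$, so it is gradient-like. As $J$-convexity is open, functions and paths of functions can be made generic, and we allow degenerate critical points with this understanding.

A \emph{domain} is a compact almost complex 4-manifold $(\Omega,J)$ with $J$-convex boundary. It has \emph{weak}, \emph{exact} or \emph{Stein type} if $J$ is tamed, respectively, by a symplectic form $\omega$, by a form $d\lambda$, or by a form $d\lambda_\psi$. No boundary condition is imposed on $\omega$, $\lambda$ or $\psi$. Consequently \emph{each type passes to subdomains}. Each type also survives small perturbations of $J$.

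\begin{lemma}\label{lem:types}
\leavevmode
\begin{enumerate}
\item A domain of a given type determines a filling of that type up to deformation, and a smooth family of such domains determines a deformation. Every filling arises in this way.
\item Let $\Omega=\Omega'\cup C$, where $\Omega'$ is a subdomain and $C=\{c_-\le\Phi\le c_+\}$ for a level convex function $\Phi$ with regular level sets $\partial\Omega'=\{\Phi=c_-\}$ and $\partial\Omega=\{\Phi=c_+\}$. If $\Omega$ has a given type, then its filling is obtained from that of $\Omega'$ by attaching the Weinstein cobordism $(C,\lambda_{e^{K\Phi}})$, for $K\gg0$. If $\Phi$ has no critical points and $\Omega'$ has a given type, then so does $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the situation of (2), choose $K$ so that $e^{K\Phi}$ is $J$-convex near $C$. Compose it with a convex nondecreasing function to obtain $\tilde\Phi$, equal to $e^{K\Phi}$ plus a constant on a neighborhood $C'$ of $C$ and to zero further inside $\Omega'$. Then $L_{\tilde\Phi}\ge0$ everywhere. Let $\chi$ equal $0$ near $C$ and $1$ outside $C'$. For large $K'$ the type is again witnessed by
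\begin{equation}\label{eq:witness}
\omega+K'd\lambda_{\tilde\Phi},\qquad \chi\lambda+K'\lambda_{\tilde\Phi},\qquad\text{or}\qquad\chi\psi+K'\tilde\Phi .
\end{equation}
These data describe $\Omega'$ with $C$ attached. The last two use $\lambda$ and $\psi$ only on $\Omega'$. The first needs only a closed extension of $\omega|_{\Omega'}$, which exists when $C$ is a collar. This proves (2), given (1).

For (1), consider the set of taming symplectic forms, the set of 1-forms $\lambda$ which restrict to positive contact forms for the complex tangencies and for which $d\lambda$ tames $J$, and the set of $J$-convex functions with $\partial\Omega$ as regular maximal level set. Each is convex. The relevant one is nonempty, by \eqref{eq:witness} with $C=\partial\Omega$. An element for $J$ gives one for all nearby structures, after a small correction in the exact case, so families give deformations. Finally, a Stein filling comes with its $J$, and on a weak or exact filling we take any tame $J$ preserving $\xi$.
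\end{proof}

\subsection{Symplectic handles}\label{sec:handles}
Let $(F,\beta)$ be a compact Weinstein surface with Liouville field $Z_\beta$. On $F\times\RR^2$ consider
\begin{equation}\label{eq:handle}
\lambda=\beta+4t\,dx+2x\,dt,\qquad Z=Z_\beta+2t\,\partial_t-x\,\partial_x .
\end{equation}
Suppose that $F$ is embedded twice, disjointly, in $(M',\xi')$, so that a contact form restricts to $\beta$ on both copies. Avdek \cite{Avd21} attaches $F\times[-\delta,\delta]_t\times[-1,1]_x$ along $\{x=\pm1\}$ to neighborhoods of the two copies. We call the resulting Weinstein cobordism a \emph{handle modeled on $F$}. On the boundary, it removes two standard contact handlebodies and identifies their boundaries to a convex surface. This is the \emph{belt surface}, the intersection of the positive boundary with the unstable manifolds of $Z$. When $F=DT^*S^1$ we have a \emph{round 1-handle}, attached along two Legendrian knots. It is equivalent to a Weinstein 1-handle followed by a 2-handle along their connected sum.

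The stable manifolds of $Z$ form the \emph{core}, the product of the skeleton of $F$ with $\{t=0\}$. The backward Liouville flow carries any Weinstein cobordism into an arbitrarily small neighborhood of its negative boundary and its stable manifolds. So to recognize a handle it suffices to find the model \eqref{eq:handle} near the stable manifolds. The faces $\{x=\pm1\}$ may be replaced by other hypersurfaces transverse to $Z$.

A Weinstein cobordism is attached to a weak filling as in \eqref{eq:witness}: one extends $\omega$ as a closed form and adds a large multiple of the differential of the Liouville form, cut off in a collar. Linear interpolation shows that the choices do not affect the deformation class.

\subsection{Mixed tori and slopes}\label{sec:tori}
A convex torus $T=T^2\times\{1\}$ is \emph{mixed} in the sense of \cite{CM18} if $T^2\times[0,1]$ and $T^2\times[1,2]$ are basic slices whose union is virtually overtwisted. Each slice is given by a bypass on $T$. The slices having opposite signs means that the two bypasses end on the same dividing curve, and so straddle the other one; see \cite[Section 3]{CM18} and \cite{CM19}. Hence Definition~\ref{def:mixed} holds with $g=1$.

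Normalize the dividing slopes of $T^2\times\{0,1,2\}$ to be $-1,\infty,s_2$. For an integer $n$, the \emph{splitting with slope $n$} is obtained by cutting along $T$ and filling both new boundary tori with tight solid tori of meridional slope $n$. If $T$ is the belt surface of a round 1-handle, then the negative boundary of the handle is such a splitting. It is overtwisted unless $0\le n\le s_2-1$ \cite[Section 2]{CM18}.

\section{Proof of Theorem~\ref{thm:main}}

Since $(M,\xi)$ is fillable, it is tight. We orient $\Sigma$ so that $P\subset R_+$. We call $e_1,\dots,e_g$ \emph{fat} and all other dividing curves \emph{thin}. By the condition on endpoints, every component of $\Sigma\setminus\Gamma$ has a thin boundary curve.

We first enlarge $W$ to a domain $X$ in which a lift of $P$ closes up to a holomorphic disk. Moving this disk produces a hypersurface $Y$ whose neighborhood is fibered by holomorphic curves. We then use a function with one saddle point on the base of this fibration to shrink the filling through subdomains. Passing the saddle removes the handle.

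We begin with a neighborhood of $\Sigma$. On $S^1\times\RR^2$, with coordinates $(\theta,r,\phi)$ and angles of period $2\pi$, put
\[
\alpha_0=(1-r^2)\,d\theta+r^2d\phi,\qquad q=re^{i(\phi-\theta)},\qquad f_0(r)=\tfrac12r^2-\log r .
\]
Since $\alpha_0=d\theta+r^2\,d\arg q$, this is the standard tight neighborhood of a transverse knot. Its Reeb field is $\partial_\theta+\partial_\phi$. Let $V(c)=\{r\le c\}$, and let $A(c)\subset V(c)$ be the annulus $\{r\sin\phi=0\}$. The bypasses are used only to obtain the inequality $r_1>1$ below.

\begin{lemma}\label{lem:nbhd}
After a convex isotopy of $\Sigma$, there are a contact form $\alpha$ for $\xi$, numbers $0<r_0<1<r_1$, and a complex structure $j$ and a function $f$ on $\Sigma\setminus\Gamma$ such that:
\begin{enumerate}
\item the dividing curves $e$ have disjoint neighborhoods $V_e$ with $(V_e,\alpha,\Sigma\cap V_e)\cong(V(r_e),\alpha_0,A(r_e))$, where $r_e=r_1$ if $e$ is fat, $r_e=r_0$ if $e$ is thin, and $R_+$ corresponds to $\phi=0$;
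\item on $(\Sigma\setminus\Gamma)\cap V_e$ the function $q$ is holomorphic and $f=f_0(r)$;
\item $f$ is strictly subharmonic, and $\alpha$ restricts to $\lambda_f=-df\circ j$ on $\Sigma\setminus\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify a narrow annulus about each dividing curve with $A(r_e)$. There (2) prescribes $j$ and $f$, and $\lambda_f=(1-r^2)\,d\theta$ agrees with $\alpha_0$.

Consider a component of $\Sigma\setminus\Gamma$. Because $r_1>1$, the Liouville field points out of each fat end $\{0<r\le r_1\}$ along $r=r_1$, and this circle has $\lambda_f$-length $2\pi(r_1^2-1)$. The complement of the thin ends is built by attaching Weinstein 1-handles to the fat ends, or to a small disk if there are none. Take $r_1$ close to $1$ and the handles of small area, so that each resulting boundary circle has length less than $\pi$. For small $r_0$, the circle $r=r_0$ of a thin end has greater length and a greater value of $f$, so it can be joined on by a trivial cobordism. We obtain a Liouville form $\beta$ with Lyapunov function $f$. Near the zeros of $\beta$ these are standard, and $\beta=-df\circ j$ for a standard $j$. Elsewhere $df\wedge\beta>0$, and the same equation determines $j$.

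These forms fit together to define a foliation on $\Sigma$ divided by $\Gamma$, and we realize it by (F1). Since the foliation determines the germ of $\xi$, after decreasing $r_0$ we have everything required, with one exception: for a fat curve, only a neighborhood of $A(r_1)$ in $V(r_1)$ has been embedded.

Fix one side of $\Sigma$. The isotopy just made is the identity near $\Gamma\times\RR$, so the 1-handles of (F2) can be prolonged along $\Gamma\times\RR$ to the new $\Sigma$. Attaching them gives a convex surface $\Sigma'$ containing the annuli $A_i=A(1)$ about the $e_i$. These annuli are bounded by circles of singularities. The 2-handles give disjoint compressing disks $\Delta_i$ on the far side of $\Sigma'$. The curve $\partial\Delta_i$ crosses $A_i$ once, misses the other annuli, and meets the dividing set in one further point. A regular neighborhood $T_i\subset\Sigma'$ of $A_i\cup\partial\Delta_i$ is therefore a punctured torus, which meets the dividing set in $e_i$ and one arc.

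Make the curves $\partial T_i$ Legendrian by (F1), relative to the $A_i$. Follow this by a large translation in the invariant neighborhood, cut off near the $A_i$, so that the new surface lies on the far side of the old one. Each $T_i$ and a disk together bound a solid torus $V_i$ on the far side, namely a regular neighborhood of $A_i\cup\Delta_i$. Since $\partial T_i$ meets the dividing set twice, it has twisting $-1$. So the disk can be made convex, and by tightness its dividing set is one arc. After the edge is rounded, $\partial V_i$ has two dividing curves. One is the longitude $e_i$, and by tightness the other is parallel to it.

Let $V^0\subset S^1\times\RR^2$ be the product of $S^1$ with the corresponding half of the disk of radius $2$, with corners rounded. Its boundary is also convex with two longitudinal dividing curves. Choose a diffeomorphism $V^0\to V_i$ which extends the given identification near $A(1)$ and matches the dividing sets, together with the foliations near them. Use (F1) relative to $A(1)$ to move $\partial V^0$ until the boundary foliations match everywhere. We do this in the invariant neighborhood of an $S^1$-invariant contact vector field. Such a field preserves $\{\alpha_0(\partial_\theta)=0\}=\{r=1\}$, so $V^0$ continues to contain its half of $V(1)$. By (F3) we obtain a contactomorphism $V^0\to V_i$. We may take it to be the given one near $A(1)$, since the foliation determines the germ.

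Do this on both sides of $\Sigma$. The halves combine to give disjoint contact embeddings of neighborhoods of $V(1)$, meeting $\Sigma$ only in the required annuli. Decrease $r_1>1$ so that these neighborhoods contain $V(r_1)$, and extend the contact form over $M$.
\end{proof}

On $\RR_s\times M$ choose an $s$-invariant almost complex structure $J$ which sends $\partial_s$ to the Reeb field and is $d\alpha$-compatible on $\xi$. Then $\lambda_s=\alpha$ and $L_s\ge0$. We require $q$ to be holomorphic over each $V_e$. We also require the Reeb projection $p$, from a Reeb thickening of $\Sigma\setminus\Gamma$ to $\Sigma\setminus\Gamma$, to be holomorphic. Let $U$ be the union of this thickening and the $V_e$. Extend $f$ to the thickening as $f\circ p$. Extend $\phi$ as the Reeb time from $R_+$, or $\pi$ plus the Reeb time from $R_-$. Since $\lambda_{s-f}=d\phi$, the function
\[
w=e^{s-f+i\phi}
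\]
is holomorphic. It extends to a submersion on $\RR\times U$, and $\RR\times\Sigma=\{\operatorname{Im}w=0\}$. Over the thickening of $R_\pm$, the map $(p,w)$ is a biholomorphism onto the product of $R_\pm$ with a sector. Over $V_e$ we have holomorphic coordinates
\[
z=e^{r^2/2-s-i\theta}\quad\text{and}\quad w,\qquad\text{with}\qquad q=zw,\quad s=-\log|z|+\tfrac12|zw|^2 .
\]
For each fat curve $e_i$ we add the complex line $C_i=\{z=0\}$ to this chart, and we set $E=(\RR\times M)\cup C_1\cup\dots\cup C_g$. For real $t$ let $\Lambda_t=\{w=t\}\subset E$. If $\pm t>0$, this properly embedded curve is the graph of $f+\log|t|$ over $R_\pm$, with its fat punctures filled in.

Next we choose a boundary. There is a smooth, radial, strictly subharmonic function $G\le f_0$ on $\{|q|\le r_1\}$ which equals $f_0$ near the boundary. Indeed $rf_0'=r^2-1$ is positive at $r_1$, so we may take $rG'$ to be a regularized maximum of $r^2-1$ and a small positive multiple of $r^2$. Let $h=f_0-G\geq0$ on the fat $V_e$ and $h=0$ elsewhere, and put $\rho=s-h$. Over a fat $V_e$,
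\[
\rho=\log|w|+G(zw).
\]
Thus $e^{2\rho}$ is smooth on $E$, with $L_{e^{2\rho}}\ge0$. Wherever $\rho$ is finite, it is level convex and has no critical points. Over a fat $V_e$, this holds because $L_\rho$ vanishes only on $\ker dq$, where $\partial\rho\ne0$.

Fix $t_*>0$ so small that
\begin{equation}\label{eq:tstar}
-\log t_*-3>\max G\qquad\text{and}\qquad-\log t_*-3>f\ \text{ on the closure of }\Sigma\setminus\textstyle\bigcup V_e .
\end{equation}
Put $t_0=t_*/2$, and choose $\ell>1$ so that $s>-\ell$ wherever $|w|\ge t_0/2$.

Represent $W$ by a domain. Attach to it a collar, followed by the part $\{s\ge-\ell\}$ of $E$, which includes the $C_i$. On the collar, interpolate between the two almost complex structures through structures which preserve $\xi$ on each level, with its orientation and coorientation. These form a contractible space, and they make each level $J$-convex. Call the result $\widehat X$, and let $O\subset\widehat X$ be the complement of $\{s\ge-\ell\}$. We count $O$ as part of every sublevel set. By Lemma~\ref{lem:types}, each domain $\{s\le c\}$ has the type of $W$ and represents $W$. Set
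\[
X=\{\rho\le0\}\subset\widehat X .
\]

\begin{lemma}\label{lem:tame}
$X$ is a domain of weak type.
\end{lemma}

\begin{proof}
It is compact, since $|z|$ and $|w|$ are bounded on it in each fat chart. Take a taming symplectic form on $\{s\le0\}$ and extend it as a closed form over the cylindrical end. It is exact over each $V_e$, so the extension $\omega$ can be chosen to vanish near the $C_i\cap X$.

Choose $\sigma(s)$ which vanishes for $s\le-1$, has $\sigma',\sigma''>0$ for $s>-1$, and equals $s+e^{-2s}$ plus a constant for large $s$. Near $C_i$, up to a constant,
\[
\sigma=-\log|z|+\tfrac12|zw|^2+|z|^2e^{-|zw|^2}.
\]
So $d\lambda_\sigma$ extends to a smooth closed form on $X$. It is nonnegative on complex lines, and positive on them in $\{-1<s<\infty\}$. Along $C_i$ it is positive on all complex lines except $TC_i$. Hence $\omega+K\,d\lambda_\sigma$, for large $K$, fails to tame $J$ only on the $TC_i$. Add a small multiple of $d\lambda_{\chi|w|^2}$, where $\chi$ is a cutoff function equal to $1$ near the $C_i\cap X$.
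\end{proof}

On $\{0\}\times V_{e_0}\subset\partial X$ the functions $(\theta,w)$ are coordinates. For small $x$ define the totally real annuli
\[
\mathcal A_x=\{\operatorname{Im}w=x,\ |\operatorname{Re}w|<2t_0\}\subset\{0\}\times V_{e_0}.
\]
We write $\mu$ for the Maslov index of a disk with boundary on one of them. It is even.

\begin{lemma}\label{lem:disks}
Every nonconstant holomorphic sphere in $\widehat X$ meets $O$. If $u$ is a nonconstant holomorphic disk with boundary on $\mathcal A_0$, then:
\begin{enumerate}
\item the interior of $u$ lies in the interior of $X$, $u$ is transverse to $\partial X$, and $\theta\circ u$ has positive derivative along the boundary;
\item if $t_1$ is the maximum (respectively, minimum) of $w\circ u$ on the boundary, and $u$ misses $\Lambda_t$ for all $t>t_1$ (respectively, $t<t_1$), then $w\circ u$ is constant near a boundary point where $t_1$ is attained;
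\item if $\theta\circ u$ has degree one and $u$ misses $O$, then $\mu(u)=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a sphere in $E$ the subharmonic function $e^{2\rho}$ is constant. Its positive levels are $J$-convex, and its zero set is a union of copies of $\CC$. So the sphere is constant.

The first two claims of (1) are the maximum principle and the Hopf lemma. They imply that $\lambda_\rho$ is positive on the boundary of $u$, and $\lambda_\rho=(1-r^2)\,d\theta$ on $\mathcal A_0$.

For (2), note that $w\circ u$ is real on the boundary, so it extends across the boundary by Schwarz reflection. If it were not constant it would be open, and would take real values beyond $t_1$. By symmetry it would take them on the disk itself.

For (3), regard $u$ as a disk in $E$. If $w\circ u$ vanished on the whole boundary, unique continuation would put $u$ inside $\RR\times e_0$, where its boundary is not contractible. So suppose that the maximum $t_1$ is positive; the case of a negative minimum is the same. The curves $\Lambda_t$ with $t>t_1$ miss the boundary of $u$, and miss $u$ altogether when $t$ is large. By positivity and homotopy invariance of intersections, they all miss $u$. By (2) and unique continuation, $u$ parametrizes a disk in $\Lambda_{t_1}$. The form $dw$ trivializes its normal bundle and is real on $T\mathcal A_0$. So the normal Maslov index is $0$, and $\mu(u)=2$.
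\end{proof}

We now perturb $J$ slightly in $O$, so that all simple spheres, and all simple disks with boundary on $\mathcal A_0$, are regular if they meet $O$ \cite{MS12}. This affects none of the preceding statements.

\begin{lemma}\label{lem:family}
The regions $R_\pm$ are connected and planar, with boundary $e_0\cup\dots\cup e_g$. There is a smooth family $D_t$, $|t|\le t_0$, of disjoint embedded holomorphic disks in $X$ such that:
\begin{enumerate}
\item the boundaries foliate $\mathcal A_0\cap\{|w|\le t_0\}$, and $\partial D_t$ contains the point $(\theta,w)=(0,t)$;
\item $D_t=\Lambda_t\cap X$ for $t$ near $\pm t_0$;
\item $D_t$ misses $\Lambda_{t'}$ for $|t'|>t_0$, and meets each $C_i$ once, transversely.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Lambda_t$ we have $\rho=\log|t|+f-h$. By \eqref{eq:tstar}, the part of $\Lambda_{\pm t_0}\cap X$ over a component of $R_\pm$ is that component with its fat punctures filled in and its thin ends truncated. Over $P$ this is a disk $D_{t_0}$ with boundary on $\mathcal A_0$. It has $\mu=2$, it meets each $C_i$ once, and its boundary has degree one in $\theta$.

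An embedded disk with $\mu=2$ has normal Maslov index $0$. Its normal Cauchy--Riemann operator is therefore onto, and the kernel is spanned by a nowhere vanishing section \cite{HLS97}. So the nearby disks form a one-parameter family of disjoint embedded disks, whose boundaries move across $\mathcal A_0$ with nowhere zero speed. We parametrize them as in (1), and follow the family from $D_{t_0}$ in the direction of decreasing $t$.

We claim that the family continues as long as the boundaries remain in $\{|w|\le t_0\}$. The areas of two members differ by the integral of the taming form over the annulus between their boundaries, so the areas are bounded. Consider a Gromov limit \cite{FZ15}. By Lemma~\ref{lem:disks}(1), it has exactly one nonconstant disk component $u$, of degree one. This disk is embedded near its boundary, hence simple. If it meets $O$, regularity gives $\mu(u)-1\ge0$, so $\mu(u)\geq2$. Otherwise $\mu(u)=2$ by Lemma~\ref{lem:disks}(3). Each nonconstant sphere covers a regular simple sphere, so has $c_1\ge1$. As $2=\mu(u)+2\sum c_1$, there are no spheres, and the convergence is smooth. Finally, a simple limit of embedded curves has no interior singularities or double points \cite{McD91}. This proves the claim.

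There is thus a first member $D$ whose boundary touches $\{w=-t_0\}$. Up to and including $D$, the boundaries miss $\Lambda_{t'}$ for $|t'|>t_0$. By positivity and homotopy invariance of intersections, so do the disks. In the same way each disk meets each $C_i$ once, transversely. Any two members are disjoint, since their boundaries are always disjoint and nearby members are disjoint.

By Lemma~\ref{lem:disks}(2) and unique continuation, $D$ is a component of $\Lambda_{-t_0}\cap X$. It lies over the component $P'$ of $R_-$ adjacent to $e_0$. Since $D$ is a disk, $P'$ is planar and has no thin boundary curve other than $e_0$. Since $D$ meets every $C_i$, every fat curve is a boundary curve of $P'$. As $\Sigma$ is connected, it is the closure of $P\cup P'$. Statement (2) now follows from local uniqueness of the family.
\end{proof}

Let $Y$ be the union of the disks $D_t$ and the curves $\Lambda_t\cap X$ with $|t|\ge t_0$.

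\begin{lemma}\label{lem:fibration}
For small $\delta>0$ there are a neighborhood $N$ of $Y$ in $X$ and a proper submersion $\pi=t+ix\colon N\to\RR+i(-\delta,\delta)$, with holomorphic fibers, such that $Y=\{x=0\}$ and $\pi=w$ near $\{|t|\ge t_0\}$.
\end{lemma}

\begin{proof}
By regularity, the $D_t$ extend to a family $D_{t,x}$ with boundary on $\mathcal A_x$, passing through $(\theta,w)=(0,t+ix)$. For $t$ near $\pm t_0$ these are the fibers of $w$, by local uniqueness.

A nonzero tangent vector to the parameter space gives a section of the normal bundle of a disk, solving the linearized equation. If the vector has no $x$-component, the section vanishes nowhere, as above. Otherwise it is nowhere tangent to $\mathcal A_x$ along the boundary. It then has winding number zero, because the normal Maslov index is zero. Interior zeros count positively by the similarity principle, so again there are none. Thus the evaluation map is a local diffeomorphism.

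Complete the family by the fibers of $w$ for $|t|\ge t_0$. The evaluation map is injective on the compact set $\{x=0\}$ by Lemma~\ref{lem:family}, hence on $\{|x|<\delta\}$ for small $\delta$. Let $\pi$ be the parameter.
\end{proof}

We now return to a domain representing $W$, by removing the $C_i$. Choose $0<\eta<1/4$ so that $\rho<-3\eta$ on the part of $\bigcup D_t$ where $s\ge1$. This is possible because that part, with its points on the $C_i$, is a compact subset of the interior of $X$. For large $R$ put
\[
\rho_R=\smax{\eta}(\rho,\,s-R)=s-h_R,\qquad\Omega=\{\rho_R\le0\}\subset X\cap\{s\le R\}.
\]
Here $h_R$ is a smooth nonnegative function on $M$.

\begin{lemma}\label{lem:omega}
For large $R$ the following hold.
\begin{enumerate}
\item Over the thickening of $R_\pm$ we have $\rho_R=\log|w|+k(p)$, where $k$ is exhausting and strictly subharmonic, with critical values less than $-\log t_*-2$.
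\item The function $\rho_R$ is level convex, and satisfies \eqref{eq:star} for $Y$ and $t_*$ at level $0$.
\item The domain $\Omega$ is deformation equivalent to $W$, by a deformation which carries $\Sigma$ to $Y\cap\partial\Omega$ up to convex isotopy.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $k=f-h_R$ equals $\smax{\eta}(G,f_0-R)$ on the fat ends and $f$ elsewhere. At a point of a fat end where $k>\max G+2\eta$, we have $k=f_0-R$ and $r<1$, so $dk\neq0$. Thus (1) follows from \eqref{eq:tstar}.

Let $0\le\tau\le1$. Over a fat $V_e$, the function $s-\tau h_R$ is $-\log|z|$ plus a strictly subharmonic function of $q$. Elsewhere it is $s$. It is therefore level convex. So the subdomains $\{s\le\tau h_R\}$ of $\{s\le R\}$ give a deformation from $\{s\le0\}$ to $\Omega$.

Consider the hypersurface $Y_0=\RR\times\Sigma$, fibered by $t=w$. If $d(s-\tau h_R)|_{Y_0}=a\,dt$ at some point, then evaluating on $\partial_s$ gives $at=1$. By Lemmas~\ref{lem:convex} and~\ref{lem:star}, with $0$ in place of $t_*$, all the surfaces $Y_0\cap\{s=\tau h_R\}$ are convex. They join $\Sigma$ to $S_0=Y_0\cap\partial\Omega$. By (1), the points of $S_0$ at which $d\rho_R$ vanishes on the fiber have $|t|>t_*$. So $\rho_R$ satisfies \eqref{eq:star} on $Y_0$ for $t_*$ as well.

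It remains to compare $S=Y\cap\partial\Omega$ with $S_0$. By the choice of $\eta$, the disks $D_t$ meet $\partial\Omega$ only in their boundaries and in $\{s=R\}$. So $S$ and $S_0$ differ only near the $C_i$, in the range $|t|<t_0$.

The disks meet $C_i$ in an embedded arc $\gamma(t)$, with $\gamma(t)=t$ near $\pm t_0$. This arc misses the real rays $\{|w|>t_0\}$. Choose a closed round disk $Q\subset C_i$, centered at $0$, which contains $\gamma$ in its interior and on which $\rho<-3\eta$. For large $R$, the set $\{s=R,\ w\in Q\}$ in this chart lies in $\partial\Omega$ and has coordinates $(\theta,w)$. As $R\to\infty$, the contact form on it converges to $d\theta$, because $r=|zw|\to0$. Each $D_t$ is a graph over $z$ near $C_i$. So the disks meet $\{s=R\}$ transversely, in an annulus parametrized by $(\theta,t)$ which converges in $C^1$ to $S^1\times\gamma$. In particular $d\rho_R$ does not vanish on the fibers there, which proves (2).

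Move this annulus linearly to $S^1\times\gamma$. Then isotope $\gamma$ to $[-t_0,t_0]$, relative to its ends and avoiding the real rays. This is possible because $Q$ slit along the rays is a disk. We obtain an isotopy from $S$ to $S_0$. For large $R$, the circles $\{t=\mathrm{const}\}$ in the moving annuli remain positively transverse to the contact structure. So the hypotheses of Lemma~\ref{lem:convex} hold throughout, and (3) follows.
\end{proof}

Condition \eqref{eq:star} is open. After decreasing $\delta$, we may therefore choose $0<\eta_1<1$ so that
\begin{equation}\label{eq:open}
\parbox{0.8\textwidth}{at each point of $N\cap\{-\eta_1\le\rho_R\le0\}$ where $d\rho_R$ vanishes on the fiber, we have $d\rho_R=a\,dt+a'dx$ with $a\,(t-t_*)>0$.}
\end{equation}
We next define the saddle. We place it at $t_*$, where the fibration is a holomorphic product, so that no normal form will be needed along the disks $D_t$. Let $b$ be an even function on $(-\delta,\delta)$ which equals $x^2$ near $0$, has $b'>0$ for $x>0$, and tends to $\infty$ at $\pm\delta$. On $N\cap\Omega$ put
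\[
H=2(t-t_*)^2-b(x),
\]
and let $N_0$ be the compact set $\{H\ge-1\}$.

By Lemma~\ref{lem:omega}(1) we can choose a small closed disk $B$ about $t_*$, and a number $k_1$ above all critical values of $k$, with the following properties. Over $B$ we have $\pi=w$, $b=x^2$ and $H>-1$. Moreover, $\rho_R<-2$ at all $(p,w)$ with $w\in B$ and $k(p)\le k_1$. Put $N_*=\pi^{-1}(B)\cap\Omega$, let $N_1$ be the closure of $N_0\setminus N_*$, and let $F=\{k\le k_1\}\subset P$. The surface $F$ is diffeomorphic to $\overline P$.

\begin{lemma}\label{lem:psi}
There is a bounded positive function $\kappa$ on $N\cap\Omega$, equal to $e^{K_0k(p)}$ on $N_*$ for some $K_0>0$, such that $\Psi=H+\varepsilon\kappa$ is level convex on $N_0$ for all small $\varepsilon>0$.
\end{lemma}

\begin{proof}
Fix a metric. The quadratic form $L_H$ vanishes on vertical vectors, since $H$ is constant on the holomorphic fibers. On $N_1$ we have $dH\ne0$, so the kernel of $\partial H$ is exactly the vertical bundle. Hence there is a constant $c$ with
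\[
|L_H(v)|\le c\,|\partial H(v)|\,|v|\qquad\text{on }N_1 .
\]

Choose $\kappa_0$ which is strictly subharmonic on each fiber and equals $k$ on $N_*$. To do so, use $k$ on the fibers with $|t|\ge t_0$, use any strictly subharmonic function on each disk $D_{t,x}$, and patch by a partition of unity on the base. Put $\kappa=e^{K_0\kappa_0}$. Then $L_\kappa=K_0\kappa\,(L_{\kappa_0}+K_0|\partial\kappa_0|^2)$ and $\partial\kappa=K_0\kappa\,\partial\kappa_0$. So for large $K_0$,
\begin{equation}\label{eq:DF}
L_\kappa(v)>c\,|\partial\kappa(v)|\qquad\text{for all vertical unit vectors $v$ over }N_1 .
\end{equation}

On $N_*$, the function $\Psi$ is a sum of strictly subharmonic functions of $w$ and of $p$, so it is $J$-convex. Suppose that the claim fails on $N_1$. Then there are $\varepsilon_n\to0$ and unit vectors $v_n\to v$ with $\partial H(v_n)=-\varepsilon_n\partial\kappa(v_n)$ and $L_H(v_n)+\varepsilon_nL_\kappa(v_n)\le0$. The first relation shows that $v$ is vertical. Together they give $L_\kappa(v_n)\le c\,|\partial\kappa(v_n)|$. In the limit this contradicts \eqref{eq:DF}.
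\end{proof}

Fix $0<c_0<1/4$ so small that the disk $\{|w-t_*|^2\le4c_0\}$ lies in the interior of $B$. Let $c_1=\max H+2$. Put $\rho'=c_1+K_1\rho_R$, with $K_1$ so large that $\rho'\ge-1$ only where $\rho_R\ge-\eta_1$. We take $\varepsilon$ small enough that $\varepsilon\kappa<c_0$, and define
\[
\Phi=m(\rho',\Psi)
\]
as in \eqref{eq:max}, regarding each function as $-\infty$ where it is not defined. We take the regularization so sharp that, where $\Phi\geq-1/4$, we have $\Phi\le\max(\rho',\Psi)+1/10$, with $\Phi=\max(\rho',\Psi)$ when the two differ by $1/10$ or more. On this set each function contributes only where it exceeds $-1/2$, and there it is level convex. So $\Phi$ is smooth and level convex on $\{\Phi>-1/4\}$. Its top level $\{\Phi=c_1\}$ is $\partial\Omega$. Note also that $\Phi=\Psi$ on $(F\times B)\cap\{\Phi>-1/4\}$.

\begin{lemma}\label{lem:phi}
For small $\varepsilon$, the critical points of $\Phi$ in $\{\Phi\ge-c_0\}$ are the points $(p,t_*)$ with $p\in P$ and $dk(p)=0$. Their values lie in $(0,c_0)$. Moreover, $\Phi$ satisfies \eqref{eq:star} at every level in $[c_0,c_1]$.
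\end{lemma}

\begin{proof}
Outside $N_0$ we have $\Phi=\rho'$, which has no critical points. Also $Y\cap\Omega\subset N_0$.

On $N_1$, consider the covectors $\zeta=\tau\,d\rho'+(1-\tau)\,dH$, where $0\le\tau\le1$ and $\tau=0$ unless $\rho'\ge-1$. Suppose that $\zeta$ vanishes on the fiber. If $\tau>0$, then \eqref{eq:open} applies, and the coefficient of $dt$ in $\zeta$ has positive product with $t-t_*$. If $\tau=0$, then $\zeta=dH\ne0$, and along $Y$ its coefficient of $dt$ has the same property. So $\zeta$ never vanishes, and along $Y$ it satisfies the condition in \eqref{eq:star}. These are open conditions on a compact family of covectors. They therefore persist when $H$ is replaced by $\Psi$, for small $\varepsilon$. Since $d\Phi$ is a positive multiple of one of the perturbed covectors, this settles $N_1$.

On $N_*$, both $\rho'$ and $\Psi$ restrict on each fiber to functions of $k$ with positive derivative. So $d\Phi$ vanishes on the fiber only where $dk=0$. Near such a point $\Phi=\Psi$, and at the point $d\Phi=dH$. This identifies the critical points, whose values are those of $\varepsilon\kappa$. At such a point of $Y$ with $\Phi\ge c_0$, we have $t\ne t_*$ and $d\Phi=4(t-t_*)\,dt$, as required.
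\end{proof}

We can now define the new filling. Let
\[
W'=\Omega\setminus\{\Phi>-c_0\},\qquad C=\{-c_0\le\Phi\le c_0\}.
\]
As a subdomain of $\Omega$, the domain $W'$ has the same type as $W$. The domains $\Omega\setminus\{\Phi>c\}$, for $c_0\le c\le c_1$, give a deformation from $\Omega$ to $W'\cup C$. By Lemmas~\ref{lem:star} and~\ref{lem:phi}, the hypersurface $Y$ meets each of their boundaries in a convex surface. With Lemmas~\ref{lem:omega} and~\ref{lem:types}, this shows that $W$ is deformation equivalent to $W'$ with the Weinstein cobordism $(C,\lambda)$ attached, where $\lambda=\lambda_{e^{K\Phi}}$. Under this equivalence $\Sigma$ corresponds to $Y\cap\{\Phi=c_0\}$, up to convex isotopy.

\begin{lemma}\label{lem:handle}
After a Weinstein homotopy which preserves the Liouville trajectories, $(C,\lambda)$ is a handle modeled on $F$, with belt surface $Y\cap\{\Phi=c_0\}$.
\end{lemma}

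\begin{proof}
Let $C_*$ be the part of $C\cap(F\times B)$ where $2(t-t_*)^2\le c_0$. There $\Phi=\Psi$, so $x^2\le3c_0$, and $C_*$ stays away from $F\times\partial B$. On $C_*$ we have $\lambda=Ke^{K\Psi}\lambda_\Psi$, where
\[
\lambda_\Psi=\varepsilon\lambda_\kappa+4(t-t_*)\,dx+2x\,dt .
\]
This is the model \eqref{eq:handle}, centered at $t_*$. The Liouville field $Z$ of $\lambda$ is a positive multiple of the model field. So the stable manifolds form the core of the model, and they lie in $C_*$.

To remove the conformal factor, recall that for $a>0$ the form $a\lambda$ is Liouville, with the same oriented trajectories, exactly when $a+Za>0$. This condition is convex in $a$. It holds on $C_*$ for $a_0=\nu e^{-K\Psi}$, since $\lambda_\Psi$ is Liouville. Choose the constant $\nu>0$ so that $a_0<1$. Let $\chi$ be a product of nonincreasing cutoff functions of $k$ and of $(t-t_*)^2$, supported in $C_*$ and equal to $1$ near the core. Then $Z\chi\le0$. So $a=1-\chi+\chi a_0$ satisfies
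\[
a+Za=(1-\chi)+\chi\,(a_0+Za_0)+(a_0-1)\,Z\chi>0 .
\]
Near the core, $a\lambda$ is a constant multiple of the model form. Thus $(C,a\lambda)$ is a handle.

Finally, on $Y$ we have $\Phi\ge\Psi>2(t-t_*)^2$. So $Y\cap C$ lies in $N_*$ and misses the negative boundary of $C$. On $N_*$, $\Phi$ is a function of $k(p)$, $t$ and $x$ which is even in $x$. Since $\lambda_t=dx$ and $\lambda_x=-dt$, the restriction of $\lambda$ to $Y\cap C$ is a function times $\lambda_k$. Hence $\lambda\wedge d\lambda$ vanishes on $Y\cap C$, which means that $Z$ is tangent to it. Every point of $Y\cap C$ therefore flows backward to the critical set. Conversely, the unstable manifolds lie in $\{x=0\}$ near the critical set, and so remain in $Y$. This identifies the belt surface.
\end{proof}

Together with Lemma~\ref{lem:family} and the description of the boundary in Section~\ref{sec:handles}, this proves the general statement of Theorem~\ref{thm:main}.

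Suppose that $\Sigma$ is a mixed torus. Then no 1-handles are needed to construct $f$ in Lemma~\ref{lem:nbhd}. On the fat end of $P$, the function $k$ is a strictly convex function of $\log r$, so its critical set on $P$ is one nondegenerate circle of minima. Near this circle, $\lambda_\kappa$ is rotationally invariant, and so is the canonical form of $T^*S^1$ in suitable coordinates. Hence the handle is a round 1-handle. Since $(M',\xi')$ bounds a filling, it is tight, and the bound on the slope follows from Section~\ref{sec:tori}. \qed

\section{Proofs of Theorems~\ref{thm:surgery} and~\ref{thm:hyperbolic}}

\begin{proof}[Proof of Theorem~\ref{thm:surgery}]
Negative contact surgery is a sequence of Legendrian surgeries \cite{DG04}. It therefore preserves both Stein and exact fillability.

For the converse we use the torus of \cite[Section 4]{CM18} and \cite{Min22}. Take nested standard neighborhoods $N(S_+S_-(L))\subset N(S_-(L))\subset N(L)$, and perform the surgery in the smallest. The two layers between them are basic slices of opposite signs, so $T=\partial N(S_-(L))$ is a mixed torus in $M_1$. If the meridian of $L$ is given slope $0$, the three dividing slopes are $-1,\infty,1$. The only possible splitting slope is thus $0$. The corresponding splitting has two components. One is $(M,\xi)$, in which the core of the new solid torus is $S_-(L)$. Call the other $M_2$.

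Let $W$ be a Stein filling of $(M_1,\xi_1)$. Theorem~\ref{thm:main} gives a Stein filling $W'$ of $M\sqcup M_2$. A connected Stein domain of complex dimension two has connected boundary, since it has no handles of index three. So $W'$ is the disjoint union of Stein fillings $W_0$ of $M$ and $W_2$ of $M_2$. This proves the first statement.

If $r=-1$, then $M_2$ is the tight $S^3$. The core of the new solid torus in it is $S_+(L_0)$, where $L_0$ is the unknot with $\mathrm{tb}=-1$. This is a statement about the splitting of $(M_1,\xi_1)$ alone; see \cite[Section 4]{CM18} and \cite{CS25}. Now $W_2$ is Stein deformation equivalent to the ball \cite[Chapter 16]{CE12}. The round 1-handle consists of a 1-handle, which cancels this ball, and a 2-handle along $S_-(L)\#S_+(L_0)=S_+S_-(L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
By \cite[Theorem 1.1]{Bow12}, there is a closed, connected contact 3-manifold $(M,\xi)$ which is exactly fillable but not Stein fillable. Both properties survive negative contact surgery on a knot of the form $S_+S_-(L)$, by Theorem~\ref{thm:surgery} and the first paragraph of its proof. It therefore suffices to reach infinitely many hyperbolic homology spheres by such surgeries.

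We first arrange that $M$ is an integral homology sphere. Choose a framed link in $M$ on which surgery gives $S^3$, and make it Legendrian. A connected sum with a small right-handed trefoil of $\mathrm{tb}=1$ raises the contact framing of a component by $2$. It does not change the homology of the surgered manifold. Do this until each contact framing exceeds the chosen framing by at least $3$. Then stabilize each component, using both signs, until the excess is $1$. Legendrian surgery on this link gives a homology sphere.

Now let $L_1$ be a positive $(2,5)$ torus knot with $\mathrm{tb}=3$ in a Darboux ball of $M$. By Myers \cite[Theorem 1.1]{Mye93} and Thurston's hyperbolization theorem, any knot in the exterior of $L_1$ is homotopic there to a knot $L_2$ such that $M\setminus(L_1\cup L_2)$ is hyperbolic of finite volume. Apply this to a meridian of $L_1$, so that the linking number is $1$, and make $L_2$ Legendrian.

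Let $M_n$ be the result of surgery on $L_1$ and $L_2$ with smooth coefficients $-n/(n^2+1)$ and $-n$. Its first homology is presented by
\[
\begin{pmatrix}-n&n^2+1\\1&-n\end{pmatrix},
\]
which has determinant $-1$. So $M_n$ is an integral homology sphere. Since $\mathrm{tb}(S_+S_-(L_1))=1$, for large $n$ both surgeries can be performed as negative contact surgeries on $S_+S_-(L_1)$ and $S_+S_-(L_2)$. By the hyperbolic Dehn surgery theorem \cite{Thu80}, $M_n$ is hyperbolic for large $n$, and the cores of the surgery tori are geodesics whose lengths tend to zero. By Mostow rigidity, infinitely many of the $M_n$ are distinct.
\end{proof}

\end{document}
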